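\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\VV}{\mathcal V}
\newcommand{\FF}{\mathcal F}
\newcommand{\Ball}{\mathcal B}
\newcommand{\IIC}{\mathcal C_\infty}
\newcommand{\Capa}{\mathrm{Cap}}
\newcommand{\BCap}{\mathrm{BCap}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\qS}{\mathbf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\con}{\leftrightarrow}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

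\begin{document}
\title[Wiener's Test for the free field IIC]{Wiener's Test for the incipient infinite cluster of the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop the potential theory of a critical percolation model below its upper critical dimension. For the sign clusters of the Gaussian free field on the cable graph of $\Z^d$, $d\geq3$, $d\neq6$, we find up to constants the probability that two arbitrary separated sets are connected, and we characterize the sets that the incipient infinite cluster meets infinitely often. The answers are given by the Riesz capacity of index $(d-2)/2$ for $d=3,4,5$, and by branching capacity for $d\geq7$. The proofs apply to graphs with polynomial volume growth and Green function decay, and also determine the one-arm probability on these graphs.
\end{abstract}
\maketitle

\section{Introduction}
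In \cite{Z1}, Zhu attached to every finite $A\subset\Z^d$ ($d\geq5$) a branching capacity $\BCap(A)$, which measures how likely a distant critical branching random walk is to visit $A$. The sequel \cite{Z2} shows that this capacity also decides which sets are branching recurrent, that is, visited infinitely often by the incipient infinite branching random walk. If $K_n$ is the part of $K$ at distance about $2^n$ from the origin, then
\begin{equation}\label{Zhu}
K\text{ is branching recurrent }\Leftrightarrow\ \sum_n\frac{\BCap(K_n)}{2^{n(d-4)}}=\infty .
\end{equation}
The model for this result is Wiener's Test for random walk \cite{IM}, which has the Newtonian capacity and the exponent $d-2$. Asselah, Schapira and Sousi \cite{ASS1} later proved that $\BCap$ is comparable to the Riesz capacity of index $d-4$.

Branching random walk is the mean-field picture of a critical cluster, and one would like such a theory for critical percolation itself. For Bernoulli percolation in high dimensions a capacity was introduced in \cite{ASS2}, and Schapira \cite{Sch} has shown that it too is comparable to the Riesz capacity of index $d-4$. In that regime clusters are tree-like. The low-dimensional problem is raised in \cite{ASS2} and left aside, and we know of no result of this kind for any critical percolation model in dimension $3$, $4$ or $5$.

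Here we solve the problem for the sign clusters of the Gaussian free field on a cable graph. This is a critical percolation model, introduced by Lupu \cite{Lup}, whose upper critical dimension is $6$ (see \cite{W1,CD1,CD2}). We work on a graph with vertex set $\VV$, distance $\rho$ and closed balls $\Ball(x,r)$, and we put $\br{x,y}=1+\rho(x,y)$. As in \cite{DPR2}, the volume and the Green function $G$ are assumed to satisfy
\begin{equation}\label{ass}
|\Ball(x,r)\cap\VV|\asymp r^{\alpha}\quad(r\geq1),\qquad G(x,y)\asymp\br{x,y}^{-\nu}.
\end{equation}
For $\Z^d$ we have $\alpha=d$ and $\nu=d-2$, and $d=6$ corresponds to $\nu=2\alpha/3$. Set
$$
\gamma=\max\{\nu/2,\ 2\nu-\alpha\};\qquad\text{on $\Z^d$,}\quad
\gamma=\begin{cases}(d-2)/2&\text{ if }d=3,4,5,\\ d-4&\text{ if }d\geq7.\end{cases}
$$
The Riesz capacity of index $\gamma$ of a finite set $A\subset\VV$ is
\begin{equation}\label{defcap}
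\Capa(A)=\Big(\min_{\pi}\sum_{x,y\in A}\pi(x)\pi(y)\br{x,y}^{-\gamma}\Big)^{-1},
\end{equation}
where $\pi$ runs over probability measures on $A$, and $\Capa(\emptyset)=0$. Fix a vertex $o$, and for $K\subset\VV$ let $K_n=\{x\in K:2^n\leq\br{o,x}<2^{n+1}\}$. The incipient infinite cluster (IIC) is the limit in law, as $y\to\infty$, of the cluster of $o$ conditioned to contain $y$. We call $K$ IIC-recurrent if its intersection with the IIC is almost surely infinite, and IIC-transient if it is almost surely finite. Precise definitions are in Sections 2 and 3.

\begin{theorem}\label{MT}
Assume \eqref{ass} with $\nu\neq2\alpha/3$. Every $K\subset\VV$ is either IIC-recurrent or IIC-transient, and
$$
K\text{ is IIC-recurrent }\Leftrightarrow\ \sum_{n=0}^\infty\frac{\Capa(K_n)}{2^{n\gamma}}=\infty .
$$
\end{theorem}

Behind this test is an estimate for the connection probability of any two separated sets. We write $A\con B$ if some sign cluster meets both $A$ and $B$.

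\begin{theorem}\label{MT2}
Assume \eqref{ass} with $\nu\neq2\alpha/3$. Uniformly in $o\in\VV$, $R\geq0$ and sets of vertices $A\subset\Ball(o,R)$ and $B\subset\VV\setminus\Ball(o,2R)$,
$$
\PP(A\con B)\asymp\min\Big\{1,\ \Capa(A)\sum_{n=0}^\infty\frac{\Capa(B_n)}{2^{n\nu}}\Big\}.
$$
\end{theorem}

Nothing is assumed about the shapes of $A$ and $B$. The case $R=0$ gives the probability that the cluster of a point visits an arbitrary set.

Let $K$ be a coordinate subspace of $\Z^d$ of dimension $m$. The uniform measure shows that $\Capa(K_n)\geq c2^{n\gamma}/n$ when $m\geq\gamma$ and $n\geq1$, while always $\Capa(K_n)\leq|K_n|\leq C2^{nm}$. Together with \eqref{Zhu} and \cite{ASS1}, Theorem \ref{MT} therefore gives the following.

\begin{corollary}
In $\Z^d$, $d\geq 3$, $d\neq6$, a coordinate subspace is IIC-recurrent if and only if its dimension is at least $\gamma$. For $d\geq7$, a set is IIC-recurrent if and only if it is branching recurrent for nearest-neighbour jumps.
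\end{corollary}

Thus a line is IIC-recurrent in $\Z^4$. In $\Z^5$ it is IIC-transient, although it is branching recurrent.

The vertices of a ball of radius $r$ have capacity of order $(1+r)^\gamma$. Applied to a ball and the complement of a larger ball, Theorem \ref{MT2} gives the crossing and one-arm probabilities.

\begin{corollary}\label{arm}
Assume \eqref{ass} with $\nu\neq2\alpha/3$. For $N\geq\max\{1,2R\}$,
$$
\PP\big(\Ball(o,R)\cap\VV\con\VV\setminus\Ball(o,N)\big)\asymp\min\{1,(1+R)^\gamma N^{\gamma-\nu}\}.
$$
In particular, the one-arm probability is of order $N^{-\nu/2}$ if $\nu<2\alpha/3$, and of order $N^{-(\alpha-\nu)}$ if $\nu>2\alpha/3$.
\end{corollary}

On $\Z^d$ this corollary is known from the work of Ding and Wirth \cite{DW}, Cai and Ding \cite{CD1,CD2}, and Drewitz, Pr\'evost and Rodriguez \cite{DPR2,DPR3}. On general graphs the order of the one-arm probability was found in \cite{DPR3} for $\nu<\alpha/2$; to our knowledge the remaining range is new. For general subsets of $\Z^d$ the closest earlier result is the quasi-multiplicativity theorem of \cite{CD3}, which compares connection probabilities with one another. We use none of these estimates.

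Our bounds also identify the polar sets of scaling limits. The dimension of such limits is studied in \cite{DPR5}. Write $\mathrm{cap}_\gamma$ for the capacity in $\R^d$ with kernel $|x-y|^{-\gamma}$.

\begin{corollary}\label{polar}
Let $\IIC$ be the IIC of the origin in $\Z^d$, $d\geq3$, $d\neq6$. Let $\mathcal I$ be any subsequential limit in law of $N^{-1}\IIC$, for the Fell topology on closed sets. A compact set $F\subset\R^d\setminus\{0\}$ meets $\mathcal I$ with positive probability if and only if $\mathrm{cap}_\gamma(F)>0$.
\end{corollary}

We do not settle the borderline case $\nu=2\alpha/3$. There the sums in Section 4 acquire a logarithm, and our upper and lower bounds no longer match.

The lower bounds come from the second moment method, and the main difficulty is the upper bound. We gradually give the field a mass near $A$, until no cluster from outside can reach $A$, and we control how fast the connection probability changes along the way. Bounding such a change through an exploration of the cluster is an idea of O'Donnell and Servedio \cite{OS}, developed for percolation in \cite{DM,Hut,EGPS}. For the free field we show that the relevant variance is given by an exact formula, and that a single three-point inequality bounds it sharply on both sides of the critical dimension. The mass is built from the equilibrium potential of $A$, in the spirit of the test functions that Baras and Pierre \cite{BP} used for the equation $\Delta u=u^2$.

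Section 2 contains the notation and the facts that we quote. In Section 3 we construct the IIC. Sections 4 and 5 provide convolution and three-point inequalities, and Section 6 proves the key upper bound. We treat visiting probabilities in Section 7 and Theorem \ref{MT2} in Section 8. The last two sections complete the proofs of Theorem \ref{MT} and Corollary \ref{polar}.

\section{Preliminaries.}
Our standing assumptions are the following.
\begin{itemize}
\item The graph is infinite and connected, its degrees are bounded, and its edges carry conductances $\lambda_e$ bounded away from $0$ and $\infty$.
\item The graph distance $\rho$ and the Green function $G$ of this network satisfy \eqref{ass}, with $0<\nu\leq\alpha-2$ and $\nu\neq2\alpha/3$.
\end{itemize}
The condition $\nu\leq\alpha-2$ is no restriction, and all such pairs of exponents occur \cite{Bar}. Put $\beta=\alpha-\nu\geq2$ and $k(x,y)=\br{x,y}^{-\gamma}$. We note that
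\begin{equation}\label{expo}
0<\gamma<\nu,\qquad\gamma\neq\beta,\qquad\min\{\gamma,\beta\}=\nu-\gamma .
\end{equation}

Constants $c,C$ depend only on the constants in the assumptions, unless we indicate otherwise. The relation $f\preceq g$, or $g\succeq f$, means $f\leq Cg$, and $f\asymp g$ means that both $f\preceq g$ and $g\preceq f$ hold. We put $\br{x,A}=1+\rho(x,A)$. By \eqref{ass}, a set of vertices of diameter at most $r$ can be split into at most $C(\delta)$ pieces of diameter at most $\delta r$.

\subsection{The cable graph and its Green function.}
Replace each edge by an interval of length one, called a cable. The distance $\rho$ extends to the resulting space, balls are taken in this space, and $dy$ is its Lebesgue measure. Let $X$ be the diffusion with Dirichlet form $\mathcal E(h)=\sum_e\lambda_e\int_e(h')^2dy$ on $L^2(dy)$, with law $\bP_x$ when started from $x$.

A \textbf{domain} is an open set $U$ with finite boundary, and $\tau_U$ is the exit time of $X$ from $U$. A \textbf{killing function} is a bounded measurable function $V\geq0$ with compact support. The Green function $G^U_V$ is the continuous symmetric kernel defined by
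$$
\int G^U_V(x,y)h(y)\,dy=\bE_x\int_0^{\tau_U}e^{-\int_0^tV(X_s)ds}h(X_t)\,dt .
$$
We drop $U$ from the notation when it is the whole space, and $V$ when it is zero. Then $0\leq G^U_V\leq G_V\leq G$, and the kernel $G_V-G_V^U$ is positive semidefinite.

On vertices $G$ is the Green function of the network. Elsewhere it is obtained by linear interpolation, plus a bounded nonnegative term when both points lie on one cable. So $G(x,y)\asymp\br{x,y}^{-\nu}$ for all points of the cable graph. By the Markov property,
\begin{gather}
\bP_x(X\text{ visits }y)=G(x,y)/G(y,y)\asymp\br{x,y}^{-\nu},\label{hitpt}\\
G(x,y)-G^U(x,y)=\bE_x[G(X_{\tau_U},y);\tau_U<\infty].\label{firstvisit}
\end{gather}
Testing the formula $G_V(x,x)=\sup_h h(x)^2/(\mathcal E(h)+\int Vh^2)$ with a tent function gives
\begin{equation}\label{diag}
G_V(x,x)\succeq(1+\|V\|_\infty)^{-1}.
\end{equation}
By \eqref{firstvisit} and the bounds on $G$, we may fix a constant $L\geq2$ such that, for all $x$ and $r\geq1$,
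\begin{equation}\label{restr}
G^U\geq G/2\ \text{ on }\Ball(x,r)\times\Ball(x,r),\qquad\text{where }U=\{y:\rho(x,y)<Lr\}.
\end{equation}

Let $\tau(y,r)$ be the first time at which $\rho(y,X_t)\geq r$.

\begin{lemma}\label{exit}
For every $\eps>0$ there is $\Lambda<\infty$ such that $\bE_y\exp(-\Lambda r^{-\beta}\tau(y,r))\leq\eps$ for all $y$ and all $r>0$.
\end{lemma}
\begin{proof}
Write $\tau=\tau(y,r)$. For $r\geq L$, integration of the Green function and \eqref{restr} give $\bE_y\tau\succeq r^\beta$ and $\sup_x\bE_x\tau\preceq r^\beta$. For $r<L$ the ball is a union of a bounded number of intervals, and both bounds hold with $r^2$ in place of $r^\beta$; in this range $r^2\succeq r^\beta$. Since $\bE_y\tau^2\leq2(\sup_x\bE_x\tau)^2$, the Paley--Zygmund inequality gives $\bP_y(\tau\geq cr^\beta)\geq c$. Hence $\bE_y\exp(-r^{-\beta}\tau)\leq1-c$ for all $y$ and $r$.

To travel a distance $r$, the continuous path $X$ must make $N$ successive displacements of size $r/N$. By the strong Markov property, $\bE_y\exp(-N^\beta r^{-\beta}\tau)\leq(1-c)^N$.
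\end{proof}

\subsection{The free field and its sign clusters.}
Under $\PP^U_V$, let $\varphi$ be the continuous centered Gaussian field with covariance $G^U_V$. The density of $\PP^U_V$ with respect to $\PP^U$ is proportional to $\exp(-\frac12\int V\varphi^2)$. The \textbf{clusters} are the connected components of $\{\varphi\neq0\}$. By symmetry, using only the positive clusters would change $\PP(A\con B)$ by a factor of at most two. For $\Gamma\subset\VV$, let $D(\Gamma)$ be the union of the closures of the clusters that meet $\Gamma$. Each point of $D(\Gamma)$ lies on a cable having an endpoint in $D(\Gamma)$.

We quote three facts.
\begin{itemize}
\item[(F1)] \emph{Loop soup} \cite{Lup}. There is a Poisson process of loops on the cable graph such that, for each domain $U$, the occupation field of the loops contained in $U$ has the law of $\varphi^2/2$ under $\PP^U$.
\item[(F2)] \emph{Boundedness.} Under $\PP$, all clusters almost surely have finite Newtonian capacity \cite{DPR1}. By \eqref{ass} they are therefore bounded.
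\item[(F3)] \emph{Strong Markov property} \cite{Lup}. Let $\Gamma$ be finite, $D=D(\Gamma)$, and let $\FF_D$ be generated by $D$ and the field on $D$. Under $\PP^U_V$ and given $\FF_D$, the field $\varphi\one_{D^c}$ has law $\PP_V^{U\setminus D}$.
\end{itemize}
Property (F3) for general $V$ follows from the case $V=0$, because the density factorizes over $D$ and $D^c$. In terms of (F1), tilting by this density is an independent thinning of the loops. Consequently
\begin{equation}\label{mono}
|\varphi|\text{ under }\PP^U_V\text{ is stochastically smaller than }|\varphi|\text{ under }\PP .
\end{equation}
Connection events are increasing in $|\varphi|$.

Let $x\in U$ be a vertex and $y\in U$. By (F3), the event $\{x\not\con y\}$ contributes nothing to the means of $\varphi_y\,\mathrm{sgn}\,\varphi_x$ and $\mathrm{sgn}(\varphi_x\varphi_y)$. This gives Lupu's formulas
\begin{equation}\label{two}
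\begin{split}
\E^U_V[|\varphi_y|;x\con y]&=\sqrt{\frac2\pi}\,\frac{G^U_V(x,y)}{\sqrt{G^U_V(x,x)}},\\
\PP^U_V(x\con y)&=\frac2\pi\arcsin\frac{G^U_V(x,y)}{\sqrt{G^U_V(x,x)G^U_V(y,y)}}.
\end{split}
\end{equation}
Under $\PP$, both quantities are of order $\br{x,y}^{-\nu}$.

\subsection{Some facts about capacity.}
Definition \eqref{defcap} is equivalent to
$$
\Capa(A)=\max_{\mu\geq0}\Big(2\mu(A)-\sum_{x,y\in A}\mu(x)\mu(y)k(x,y)\Big).
$$
Hence $\Capa$ is monotone and subadditive. For nonempty $A$ we also have
\begin{equation}\label{captriv}
1\leq\Capa(A)\leq(1+\diam A)^\gamma .
\end{equation}
Since $\gamma<\alpha$, the uniform measure shows that the upper bound is sharp, up to a constant, for balls.

Let $\pi$ be a minimizer in \eqref{defcap}. We call $\mu_A=\Capa(A)\pi$ the equilibrium measure of $A$. Its mass and its energy both equal $\Capa(A)$. Its potential $\psi_A(y)=\sum_x\mu_A(x)k(x,y)$ is continuous on the cable graph. The first order conditions for the minimum say that $\psi_A\geq1$ on $A$, with equality on the support of $\mu_A$. If $y'$ is a point of this support nearest to $y$, then $\br{x,y'}\leq2\br{x,y}$ for every $x$ in the support. Therefore
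\begin{equation}\label{pot}
\psi_A\geq1\text{ on }A,\qquad\psi_A\leq2^\gamma\text{ everywhere.}
\end{equation}
We will use the compact neighbourhood $\widehat A=\{y:\psi_A(y)\geq1/2\}$ of $A$. By \eqref{captriv},
\begin{equation}\label{hat}
\br{y,A}\leq2^{1/\gamma}(1+\diam A)\qquad\text{for }y\in\widehat A.
\end{equation}

\section{IIC-recurrence and IIC-transience.}
For $x\in\VV$ and $K\subset\VV$, define
$$
\qS_x(K)=\E\big[\bP_x(X\text{ visits }D(K))\big].
$$
This is the probability that an independent diffusion from $x$ meets the cluster of some point of $K$. It is subadditive in $K$, and continuous along increasing sequences of sets.

The IIC on $\Z^d$ was constructed in \cite{CD4,W2}. Werner \cite{W2} describes it as the cluster of a Brownian excursion to infinity added to a loop soup. We need only the following weak form of that description, which has a short direct proof.

\begin{prop}\label{IIC}
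As the vertex $y$ tends to infinity, the law of $\{x\in\VV:x\con o\}$ under $\PP(\,\cdot\mid o\con y)$ converges weakly in $\{0,1\}^{\VV}$. The limit $\IIC$ satisfies, for every $K\subset\VV$,
\begin{equation}\label{IICq}
1-\qS_o(K)\leq\PP(\IIC\cap K=\emptyset)\leq\sqrt{1-\qS_o(K)} .
\end{equation}
\end{prop}
\begin{proof}
Let $K$ be finite and $U=D(K)^c$. By (F3),
$$
\PP(o\not\con K\mid o\con y)=\E\Big[\frac{\PP^U(o\con y)}{\PP(o\con y)};\,o\in U\Big],
$$
and the ratio is at most one by \eqref{mono}.

Our assumptions imply the elliptic Harnack inequality \cite{GT}, so bounded harmonic functions are constant. Every subsequential limit of $G(\cdot,y)/G(o,y)$ is bounded and harmonic. Hence this ratio tends to $1$, uniformly on compact sets. Put $\eta=\bP_o(\tau_U=\infty)$. As $D(K)$ is compact, \eqref{firstvisit} gives $G^U(o,y)/G(o,y)\to\eta$ and $G^U(y,y)/G(y,y)\to1$. By \eqref{two} and dominated convergence,
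$$
\lim_{y\to\infty}\PP(o\not\con K\mid o\con y)=\E\Big[\eta\sqrt{G(o,o)/G^U(o,o)};\,o\in U\Big].
$$
Avoidance probabilities of finite sets determine the finite-dimensional distributions, so the laws converge.

The quantity $G^U(o,y)/G^U(o,o)$ is the probability that $X$, started from $y$, reaches $o$ inside $U$. It is at most $G(o,y)/G(o,o)$. Letting $y\to\infty$, we find $\eta\leq G^U(o,o)/G(o,o)\leq1$. The variable in the last expectation therefore lies between $\eta$ and $\sqrt\eta$. Since $\E\eta=1-\qS_o(K)$, Jensen's inequality gives \eqref{IICq}. Infinite sets follow by taking monotone limits.
\end{proof}

\begin{definition}
The set $\IIC$ is the \textbf{incipient infinite cluster} of $o$. A set $K\subset\VV$ is \textbf{IIC-recurrent} if $\PP(|\IIC\cap K|=\infty)=1$, and \textbf{IIC-transient} if this probability is $0$.
\end{definition}

\section{Inequalities for convolved sums.}
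One of $\br{x,w}$ and $\br{w,z}$ is at least $\br{x,z}/2$. Hence
\begin{equation}\label{3G}
\br{x,w}^{-\nu}\br{w,z}^{-\nu}\preceq\br{x,z}^{-\nu}\big(\br{x,w}^{-\nu}+\br{w,z}^{-\nu}\big).
\end{equation}

\begin{lemma}\label{conv}
Let $0<t<\alpha<s+t$. With constants depending on $s$ and $t$,
$$
\int\br{x,z}^{-s}\br{z,y}^{-t}dz\preceq
\begin{cases}\br{x,y}^{\alpha-s-t}&\text{ if }s<\alpha,\\ \br{x,y}^{-t}&\text{ if }s>\alpha.\end{cases}
$$
The same holds for the sum over $z\in\VV$.
\end{lemma}
\begin{proof}
Put $r=\br{x,y}$ and sum over dyadic annuli, using \eqref{ass}. The region $\br{z,y}\leq r/2$ contributes at most $Cr^{\alpha-s-t}$. So does the region where both $\br{x,z}$ and $\br{z,y}$ exceed $r/2$, since these two quantities are comparable there. The region $\br{x,z}\leq r/2$ contributes at most $Cr^{\alpha-s-t}$ if $s<\alpha$, and at most $Cr^{-t}$ if $s>\alpha$.
\end{proof}

In particular,
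\begin{equation}\label{GG}
\sum_{w\in\VV}\br{x,w}^{-\nu}\br{w,y}^{-\nu}\preceq k(x,y)\qquad\text{if }\nu>2\alpha/3 .
\end{equation}
The next lemma explains why the same exponent $\gamma$ appears in our upper and lower bounds.

\begin{lemma}\label{energy}
For finite nonempty $A\subset\VV$, let $f_A(y)=\sum_x\mu_A(x)\br{x,y}^{-\gamma-\beta}$. Then
$$
\iint f_A(y)\,G(y,z)^{3/2}f_A(z)\,dy\,dz\preceq\Capa(A).
$$
\end{lemma}
\begin{proof}
Put $t=\gamma+\beta<\alpha$. If $3\nu/2<\alpha$ then $t=\alpha-\nu/2$, and if $3\nu/2>\alpha$ then $t=\nu$. In both cases Lemma \ref{conv} gives
$$
\int G(y,z)^{3/2}\br{z,x'}^{-t}dz\preceq\br{y,x'}^{-\nu}.
$$
Since $t+\nu-\alpha=\gamma$, a second application gives $\int\br{x,y}^{-t}\br{y,x'}^{-\nu}dy\preceq k(x,x')$. Sum against $\mu_A(x)\mu_A(x')$.
\end{proof}

\section{Upper bounds for connecting two points to a set.}
In this section $\Gamma\subset\VV$ is finite, $D=D(\Gamma)$, and $V$ is a killing function. For points $y,z$ of the cable graph, define
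$$
u^\Gamma_V(y)=\E_V[|\varphi_y|;\,y\con\Gamma],\qquad
T^\Gamma_V(y,z)=\E_V\big[G_V(y,z)-G_V^{D^c}(y,z)\big].
$$
By (F3), $T^\Gamma_V(y,z)=\E_V[\varphi_y\varphi_z;\,y,z\in D]$. If $y$ is a vertex, the field outside its cluster is conditionally symmetric, and so
\begin{equation}\label{Tform}
T^\Gamma(y,z)=\E[|\varphi_y\varphi_z|;\,y\con z,\ y\con\Gamma].
\end{equation}

\begin{lemma}\label{sub}
We have $u^\Gamma_V(y)\leq u^\Gamma(y)\preceq\PP(y\con\Gamma)$. If $O$ is a bounded open set whose closure does not meet $\Gamma$, and $\tau$ is the exit time from $O$, then
\begin{equation}\label{subh}
u^\Gamma_V(y)\leq\bE_y\Big[e^{-\int_0^\tau V(X_s)ds}\,u^\Gamma_V(X_\tau)\Big].
\end{equation}
\end{lemma}
\begin{proof}
The first inequality is \eqref{mono}. Write $\Gamma=\{x_1,\dots,x_m\}$ and $U_i=D(\{x_1,\dots,x_{i-1}\})^c$. Decompose according to the first $x_i$ to which $y$ is connected. By (F3) and \eqref{two},
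$$
u^\Gamma_V(y)=\sqrt{\frac2\pi}\sum_i\E_V\bigg[\frac{G^{U_i}_V(y,x_i)}{\sqrt{G^{U_i}_V(x_i,x_i)}};\,x_i\in U_i\bigg].
$$
Each function $G_V^{U_i}(\cdot,x_i)$ satisfies the inequality \eqref{subh}, by the strong Markov property of $X$. Hence so does $u_V^\Gamma$. Finally, \eqref{two} and the boundedness of $G(y,y)$ give $\E^U[|\varphi_y|;x\con y]\preceq\PP^U(x\con y)$ for every domain $U$. Inserting this in the same decomposition gives $u^\Gamma(y)\preceq\PP(y\con\Gamma)$.
\end{proof}

The next lemma uses the exploration martingale of \cite{LW,DW}.

\begin{lemma}\label{tail}
Let $Q_y=G_V(y,y)-G_V^{D^c}(y,y)$. For every $s>0$,
$$
\PP_V(Q_y>s^2)\leq2u^\Gamma_V(y)/s .
$$
In particular, $\PP_V(y\con\Gamma)\leq2u^\Gamma_V(y)/\sqrt{G_V(y,y)}$.
\end{lemma}
\begin{proof}
Subdivide each cable into $2^N$ equal intervals. We reveal $\varphi$ at subdivision points, one at a time, beginning with the points of $\Gamma$. A revealed point is active if it is joined to $\Gamma$ by a chain of neighbouring revealed points at which $\varphi$ has constant sign. We continue, in breadth-first order, as long as some active point has an unrevealed neighbour. Let $H_N$ be the set of all points eventually revealed.

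The successive conditional means of $\varphi_y$ form a martingale that starts at $0$ and is bounded in $L^2$. Each increment is conditionally Gaussian, with variance equal to the decrease of the conditional variance of $\varphi_y$. Interpolating by independent Brownian bridges, we obtain a continuous martingale $M$ with the same terminal value, which we call $Y_N$. Its total quadratic variation $Q^N$ is the sum of these variances. When $H_N$ is finite, with hitting time $\sigma$, we have
$$
Y_N=\bE_y\big[e^{-\int_0^\sigma V(X_s)ds}\varphi_{X_\sigma};\sigma<\infty\big],\qquad
Q^N=G_V(y,y)-G_V^{H_N^c}(y,y).
$$
Let $\zeta$ be the first time at which $|M|=s$. Doob's inequality gives $\PP_V(\zeta<\infty)\leq\E_V|Y_N|/s$. The quadratic variation up to time $\zeta$ has mean $\E_VM_\zeta^2\leq s\,\E_V|Y_N|$. Therefore
\begin{equation}\label{weak}
\PP_V(Q^N>s^2)\leq2\E_V|Y_N|/s .
\end{equation}

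Now let $N\to\infty$. The set $D$ is compact, and each of its finitely many boundary points is the first zero of $\varphi$ along a cable, seen from a vertex. On a cable the field is absolutely continuous with respect to a Brownian bridge, so it takes both signs immediately beyond such a zero. Hence, almost surely, $H_N$ is eventually contained in any given neighbourhood of $D$. It also contains the subdivision points of $D$ and their neighbours.

If $y\in D$, it follows that $Y_N\to\varphi_y$ and $Q^N\to G_V(y,y)=Q_y$. If $y\notin D$, then for large $N$ every path from $y$ to $D$ first meets $H_N\setminus D$, and $\varphi$ is uniformly small on this set. So $Y_N\to0$, and $Q^N\geq Q_y$ eventually. The $Y_N$ are bounded in $L^2$, whence $\E_V|Y_N|\to u^\Gamma_V(y)$. Fatou's lemma and \eqref{weak} prove the first claim. The second follows because $Q_y=G_V(y,y)$ on $\{y\con\Gamma\}$.
\end{proof}

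When $\Gamma$ is one point, the following bound is an analogue of Gladkov's three-point inequality for Bernoulli percolation \cite{Gla}. Related estimates for the free field appear in \cite{CD4,DPR4}. We need it for all $\Gamma$ and $V$.

\begin{prop}\label{three}
For all $y$ and $z$,
$$
T^\Gamma_V(y,z)\leq8\sqrt{G_V(y,z)\,u^\Gamma_V(y)\,u^\Gamma_V(z)} .
$$
\end{prop}
\begin{proof}
We may assume $\Gamma\neq\emptyset$. Put $\Delta=G_V(y,z)-G_V^{D^c}(y,z)$, $a=u^\Gamma_V(y)$ and $b=u^\Gamma_V(z)$. We have $0\leq\Delta\leq G_V(y,z)$, and positive semidefiniteness gives $\Delta^2\leq Q_yQ_z$. By Lemma \ref{tail},
$$
\PP_V(\Delta>t)\leq\PP_V(Q_y>ta/b)+\PP_V(Q_z>tb/a)\leq4\sqrt{ab/t}.
$$
Integrate over $0<t<G_V(y,z)$.
\end{proof}

Above the critical dimension we also need a tree-graph bound.

\begin{lemma}\label{tree}
For all vertices $y,z$ and $0<r\leq\infty$,
$$
T^\Gamma(y,z)\preceq\sum_{w\in\VV\cap\Ball(z,r)}\br{y,w}^{-\nu}\br{w,z}^{-\nu}\,\PP(w\con\Gamma)+(1+r)^{-\nu}\qS_y(\Gamma).
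$$
\end{lemma}
\begin{proof}
Apply \eqref{firstvisit} with $U=D^c$. The point $X_{\tau_U}$ is within distance one of a vertex $w\in D$, and then $G(X_{\tau_U},z)\preceq\br{w,z}^{-\nu}$. The case $w\notin\Ball(z,r)$ gives the second term. For a fixed $w$, the diffusion from $y$ comes within distance one of $w$ with probability at most $C\br{y,w}^{-\nu}$, by \eqref{hitpt}. Summing over $w\in D\cap\Ball(z,r)$ and taking expectations gives the first term.
\end{proof}

\begin{corollary}
For all vertices $x,y,z$,
\begin{gather}
T^{\{x\}}(y,z)\preceq\br{x,z}^{-\nu}\big(k(x,y)+k(y,z)\big),\label{3pt}\\
\qS_y(\{x\})\preceq k(x,y).\label{qpt}
\end{gather}
\end{corollary}
\begin{proof}
If $\nu<2\alpha/3$, Proposition \ref{three} and \eqref{two} bound the left side of \eqref{3pt} by $C(\br{x,y}\br{y,z}\br{x,z})^{-\nu/2}$, and we apply \eqref{3G} with $w=y$. If $\nu>2\alpha/3$, Lemma \ref{tree} with $r=\infty$ bounds it by $C\sum_w(\br{x,w}\br{y,w}\br{z,w})^{-\nu}$, and we apply \eqref{3G} and \eqref{GG}.

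For \eqref{qpt}, take $D=D(\{x\})$. Since $D$ is compact, \eqref{firstvisit} gives
$$
\bP_y(X\text{ visits }D)\preceq\liminf_{z\to\infty}\br{x,z}^{\nu}\big(G(y,z)-G^{D^c}(y,z)\big).
$$
Take expectations and use Fatou's lemma and \eqref{3pt}.
\end{proof}

\section{The free field with killing.}
This section proves the main upper bound. The set $\Gamma$ is allowed to be random, so that we can later take it to be the trace of the diffusion.

\begin{prop}\label{key}
Let $A\subset\VV$ be finite and nonempty. Let $\Gamma$ be a random finite set of vertices, independent of $\varphi$, with $\Gamma\cap\widehat A=\emptyset$ almost surely. Then
$$
\PP(\Gamma\con A)\preceq\Capa(A)\,\sup_{y\in\widehat A}\PP(y\con\Gamma).
$$
\end{prop}

Fix $A$ and $\Gamma$ as in the proposition. Let $p(V)=\PP_V(\Gamma\con A)$ and $u_V(y)=\E_V[|\varphi_y|;y\con\Gamma]$, where both are averaged over $\Gamma$ as well. The first lemma bounds the effect of increasing the killing function.

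\begin{lemma}\label{step}
Let $V,W$ be killing functions. Suppose that $u_{V+tW}\leq m$ on $\{W>0\}$ for all $t\in[0,1]$. Then
$$
\sqrt{p(V)}\leq\sqrt{p(V+W)}+\Big(2m\iint W(y)\,G(y,z)^{3/2}\,W(z)\,dy\,dz\Big)^{1/2}.
$$
\end{lemma}
\begin{proof}
First fix $\Gamma$. Put $V'=V+tW$, $D=D(\Gamma)$ and $H=\frac12\int W\varphi^2$. Differentiating the density, we see that the derivative of $\PP_{V'}(\Gamma\con A)$ in $t$ is minus the covariance of $\one_{\{\Gamma\con A\}}$ and $H$ under $\PP_{V'}$. The event belongs to $\FF_D$, so
$$
\Big|\frac{d}{dt}\PP_{V'}(\Gamma\con A)\Big|^2\leq\PP_{V'}(\Gamma\con A)\,\Var_{V'}\big(\E_{V'}[H\mid\FF_D]\big).
$$
For a centered Gaussian field with covariance $g$, the variance of $\frac12\int W\varphi^2$ is $\frac12\iint W(y)W(z)g(y,z)^2dy\,dz$. We apply this to $\varphi$ and, by (F3), to the field outside $D$ given $\FF_D$. The law of total variance and Proposition \ref{three} give
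\begin{align*}
\Var_{V'}\big(\E_{V'}[H\mid\FF_D]\big)
&=\frac12\iint W(y)W(z)\,\E_{V'}\big[G_{V'}(y,z)^2-G^{D^c}_{V'}(y,z)^2\big]dy\,dz\\
&\leq\iint W(y)W(z)\,G_{V'}(y,z)\,T^\Gamma_{V'}(y,z)\,dy\,dz\\
&\leq8\iint W(y)W(z)\,G(y,z)^{3/2}\sqrt{u^\Gamma_{V'}(y)u^\Gamma_{V'}(z)}\,dy\,dz .
\end{align*}
Now average over $\Gamma$. Two applications of the Cauchy--Schwarz inequality yield
$$
\Big|\frac{d}{dt}p(V+tW)\Big|^2\leq8m\,p(V+tW)\iint W(y)\,G(y,z)^{3/2}\,W(z)\,dy\,dz .
$$
The lemma follows by integrating the derivative of $\sqrt{p(V+tW)}$.
\end{proof}

We will add the killing in layers. Write $\psi=\psi_A$, $\mu=\mu_A$ and $f=f_A$, with $f_A$ as in Lemma \ref{energy}. For $j\geq1$ let
$$
F_j=\{\psi\geq1-2^{-j}\},\qquad O_j=\{\psi>1-2^{-j}\}.
$$
Then $\widehat A=F_1\supset O_1\supset F_2\supset\dots\supset A$. The second lemma says that a suitable multiple of $f$ is likely to kill the diffusion before it crosses a layer.

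\begin{lemma}\label{layer}
For every $\eps>0$ there is $\Lambda<\infty$, not depending on $A$, such that for all $j\geq1$ and $y\in F_{j+1}$,
$$
\bE_y\exp\Big(-\Lambda2^{\beta j}\int_0^{\tau_{O_j}}f(X_t)\,dt\Big)\leq\eps .
$$
\end{lemma}
\begin{proof}
Let $r>0$ be the distance from $y$ to $O_j^c$, attained at a point $z$. For $x\in A$ put
$$
s_x=\br{x,y},\qquad r_x=\min\{r,s_x\},\qquad w_x=\mu(x)s_x^{-\gamma}(r_x/s_x)^\beta .
$$
We have $k(x,y)-k(x,z)\leq s_x^{-\gamma}-(s_x+r)^{-\gamma}\preceq s_x^{-\gamma}r_x/s_x$. By H\"older's inequality,
$$
2^{-j-1}\leq\psi(y)-\psi(z)\preceq\sum_x\mu(x)s_x^{-\gamma}\frac{r_x}{s_x}
\leq\psi(y)^{1-1/\beta}\Big(\sum_xw_x\Big)^{1/\beta}.
$$
In view of \eqref{pot}, this shows that $w:=\sum_xw_x\succeq2^{-\beta j}$.

We have $\tau(y,r_x)\leq\tau_{O_j}$, and $\br{x,X_t}\leq2s_x$ for $t\leq\tau(y,r_x)$. Therefore
$$
2^{\beta j}\int_0^{\tau_{O_j}}f(X_t)\,dt\geq2^{\beta j}\sum_x\mu(x)(2s_x)^{-\gamma-\beta}\tau(y,r_x)
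\geq c\sum_x\frac{w_x}{w}\cdot\frac{\tau(y,r_x)}{r_x^\beta}.
$$
By convexity of the exponential, the expectation in the lemma is at most $\max_x\bE_y\exp(-c\Lambda r_x^{-\beta}\tau(y,r_x))$. Apply Lemma \ref{exit}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Take $\eps=4^{-\beta-1}$ and the corresponding $\Lambda$ from Lemma \ref{layer}. Define
$$
W_j=\Lambda2^{\beta j}f\,\one_{F_j},\qquad V_j=W_1+\dots+W_j,\qquad V_0=0,\qquad m=\sup_{y\in\widehat A}u_0(y).
$$
We claim that, for all $j\geq1$,
\begin{equation}\label{decay}
u_V\leq\eps^{j-1}m\ \text{ on }F_j\qquad\text{whenever }V\geq V_{j-1}.
\end{equation}
For $j=1$ this is the first inequality of Lemma \ref{sub}. Suppose it holds for $j$, and let $V\geq V_j$ and $y\in F_{j+1}$. The closure of $O_j$ lies in $F_j\subset\widehat A$, so it avoids $\Gamma$. By \eqref{subh}, averaged over $\Gamma$, and Lemma \ref{layer},
$$
u_V(y)\leq\bE_y\exp\Big(-\int_0^{\tau_{O_j}}W_j(X_t)\,dt\Big)\cdot\sup_{F_j}u_V\leq\eps^jm .
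$$
This proves \eqref{decay}.

Apply Lemma \ref{step} to $V_{j-1}$ and $W_j$. By \eqref{decay}, Lemma \ref{energy} and the choice of $\eps$,
\begin{equation}\label{tele}
\sqrt{p(V_{j-1})}-\sqrt{p(V_j)}\preceq\big(\eps^{j-1}m\,4^{\beta j}\,\Capa(A)\big)^{1/2}\preceq2^{-j}\sqrt{m\,\Capa(A)} .
\end{equation}
Since $f\leq\psi\leq2^\gamma$, we have $\|V_j\|_\infty\preceq2^{\beta j}$. Also $A\subset F_{j+1}$. So Lemma \ref{tail}, \eqref{diag} and \eqref{decay} give
$$
p(V_j)\leq\sum_{x\in A}\frac{2u_{V_j}(x)}{\sqrt{G_{V_j}(x,x)}}\preceq|A|\,2^{\beta j/2}\eps^jm\longrightarrow0\qquad(j\to\infty).
$$
Summing \eqref{tele} over $j$, we obtain $p(0)\preceq m\,\Capa(A)$. By Lemma \ref{sub}, $m\preceq\sup_{y\in\widehat A}\PP(y\con\Gamma)$.
\end{proof}

\section{Visiting probabilities.}
We now apply Proposition \ref{key} to the cluster of a point and to the IIC. The second estimate below is the counterpart of Theorem 6.1 in \cite{Z2}.

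\begin{theorem}\label{visit}
Let $\delta>0$, let $A\subset\VV$ be finite and nonempty, and let $x$ be a vertex with $\br{x,A}\geq\delta\,\diam A$. With constants depending on $\delta$,
\begin{gather}
\PP(x\con A)\preceq\frac{\Capa(A)}{\br{x,A}^{\nu}},\label{pup}\\
\qS_x(A)\asymp\frac{\Capa(A)}{\br{x,A}^{\gamma}}.\label{qest}
\end{gather}
\end{theorem}

By \eqref{IICq}, the probability that $\IIC$ meets $A$ lies between $\qS_o(A)/2$ and $\qS_o(A)$. We prove the upper bounds here. The lower bound in \eqref{qest} is needed only for Corollary \ref{polar}, and is proved in Section 10.

\begin{proof}[Proof of the upper bounds]
Put $r=\br{x,A}$. Since $\Capa(A)\geq1$, we may assume that $r$ is large. Split $A$ into at most $C(\delta)$ pieces whose diameters are a small fixed multiple of $r$. It is enough to treat each piece, which we again call $A$. By \eqref{hat} we may thus assume that $\diam\,\widehat A\leq r$ and $\rho(x,\widehat A)\geq r/2$. Then \eqref{pup} follows from Proposition \ref{key} with $\Gamma=\{x\}$, and \eqref{two}.

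For \eqref{qest}, start $X$ from $x$, independently of $\varphi$. Let $\Gamma_t$ be the set of vertices within distance one of $X[0,t]$. If $X$ visits $D(A)$, then $\Gamma_t\con A$ for large $t$. Let $\Gamma'_t=\Gamma_t$ if $\Gamma_t\cap\widehat A=\emptyset$, and $\Gamma_t'=\emptyset$ otherwise. Then
\begin{equation}\label{split}
\qS_x(A)\leq\bP_x(\Gamma_\infty\cap\widehat A\neq\emptyset)+\sup_t\PP(\Gamma'_t\con A).
\end{equation}
By \eqref{hitpt} and the strong Markov property, every set $F$ of vertices satisfies
\begin{equation}\label{near}
\bP_x(\Gamma_\infty\cap F\neq\emptyset)\preceq\bP_x(X\text{ visits }F).
\end{equation}

If $y\in\widehat A$ is connected to $\Gamma'_t$, then so is an endpoint $w$ of the cable containing $y$. By \eqref{near} and \eqref{qpt}, $\PP(w\con\Gamma_t')\preceq\qS_x(\{w\})\preceq r^{-\gamma}$. Proposition \ref{key} therefore bounds the second term of \eqref{split} by $C\,\Capa(A)r^{-\gamma}$.

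For the first term, let $e$ be the Newtonian equilibrium measure of $F=\widehat A\cap\VV$, so that $\bP_z(X\text{ visits }F)=\sum_{w\in F}G(z,w)e(w)$ for all $z$. For $z,w\in F$ we have $k(z,w)\preceq r^{\nu-\gamma}G(z,w)$. Hence
$$
e(F)\leq2\sum_{w\in F}e(w)\psi_A(w)=2\sum_{z\in A}\mu_A(z)\sum_{w\in F}k(z,w)e(w)\preceq r^{\nu-\gamma}\Capa(A).
$$
It follows that $\bP_x(X\text{ visits }F)\preceq r^{-\nu}e(F)\preceq\Capa(A)r^{-\gamma}$. We conclude by \eqref{near}.
\end{proof}

\section{The probability of connecting two sets.}
In this section we prove Theorem \ref{MT2}. Let $o,R,A,B$ be as in that theorem. By monotone convergence we may assume that $B$ is finite, and we may assume that $A$ and $B$ are nonempty. Put
$$
c_n=\Capa(B_n),\qquad S=\sum_{n\geq0}2^{-n\nu}c_n .
$$
If $\rho(o,x)\leq3R/2$ and $z\in B_n$, then $\br{x,z}\asymp2^n$. Applying \eqref{pup} to each $B_n$, we get
\begin{equation}\label{Sup}
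\PP(x\con B)\preceq S\qquad\text{for all vertices }x\in\Ball(o,3R/2).
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem \ref{MT2}]
If $R$ is bounded by a constant, sum \eqref{Sup} over $x\in A$. Otherwise, by \eqref{hat}, we can split $A$ into a bounded number of pieces $A'$ with $\widehat{A'}\subset\Ball(o,3R/2-1)$. For $y\in\widehat{A'}$ we have $\PP(y\con B)\preceq S$, by \eqref{Sup} applied to the endpoints of the cable containing $y$. Proposition \ref{key} with $\Gamma=B$ gives $\PP(A'\con B)\preceq\Capa(A)S$. Sum over the pieces.
\end{proof}

For Wiener's Test we need the lower bound inside a domain. Taking $U$ to be the whole space in the next proposition completes the proof of Theorem \ref{MT2}.

\begin{prop}\label{lower}
If $U$ is a domain with $G^U\geq G/2$ on $(A\cup B)\times(A\cup B)$, then
$$
\PP^U(A\con B)\succeq\min\{1,\Capa(A)S\}.
$$
\end{prop}
\begin{proof}
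We use the second moment method twice. Both random variables are increasing in $|\varphi|$. So, by \eqref{mono}, their second moments may be estimated under $\PP$.

First fix $x\in A$, write $\mu_n=\mu_{B_n}$, and let
$$
Z=\sum_n\sum_{y\in B_n}\mu_n(y)|\varphi_y|\one_{\{x\con y\}} .
$$
By \eqref{two}, $\E^UZ\succeq S$. By \eqref{Tform} and \eqref{3pt},
$$
\E Z^2\preceq\sum_{n\leq m}2^{-m\nu}\Big(2^{-n\gamma}c_nc_m+\sum_{y,z}\mu_n(y)\mu_m(z)k(y,z)\Big).
$$
The innermost sum is at most $2^\gamma c_m$ by \eqref{pot}, and we use this for $m\leq n+1$. For $m\geq n+2$ it is at most $C2^{-n\gamma}c_nc_m$. By \eqref{captriv} and \eqref{expo}, $\sum_{m\geq n}2^{-m\nu}c_m\preceq2^{n(\gamma-\nu)}$. Hence $\E Z^2\preceq S$, and so $\PP^U(x\con B)\succeq S$. The Harris inequality for the Poisson process in (F1) now gives
\begin{equation}\label{first}
\E^U[|\varphi_x|;\,x\con B]\geq\E^U|\varphi_x|\cdot\PP^U(x\con B)\succeq S .
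\end{equation}

Next we show that
\begin{equation}\label{TB}
T^B(x,y)\preceq S\,k(x,y)\qquad\text{for }x,y\in A.
\end{equation}
By Lemma \ref{sub} and \eqref{Sup}, $u^B\preceq S$ on $A$. When $\nu<2\alpha/3$, \eqref{TB} is therefore a case of Proposition \ref{three}. Let $\nu>2\alpha/3$. By \eqref{Tform}, $T^B(x,y)\leq\sum_nT^{B_n}(x,y)$. For nonempty $B_n$, both $\br{x,B_n}$ and $\br{y,B_n}$ are at least $2^{n-1}$, and $\br{x,y}\leq2^{n+1}$. Apply Lemma \ref{tree} with $r=2^{n-2}$, the upper bounds of Theorem \ref{visit}, and \eqref{GG}. We obtain
$$
T^{B_n}(x,y)\preceq2^{-n\nu}c_n\,k(x,y)+2^{-n\nu}c_n2^{-n\gamma}\preceq2^{-n\nu}c_n\,k(x,y),
$$
which proves \eqref{TB}.

Finally, let $Z'=\sum_{x\in A}\mu_A(x)|\varphi_x|\one_{\{x\con B\}}$. By \eqref{first}, $\E^UZ'\succeq\Capa(A)S$. Conditioning on the cluster of $x$, and using (F3) and \eqref{mono}, we have
$$
\E[|\varphi_x\varphi_y|;\,x\con B,\ y\con B,\ x\not\con y]\leq u^B(x)u^B(y)\preceq S^2 .
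$$
The corresponding expectation on $\{x\con y\}$ is $T^B(x,y)$. So \eqref{TB} gives
$$
\E(Z')^2\preceq\Capa(A)^2S^2+\Capa(A)S .
$$
The proposition follows from $\PP^U(Z'>0)\geq(\E^UZ')^2/\E(Z')^2$.
\end{proof}

\section{Proof of Wiener's Test.}
Write $a_n=2^{-n\gamma}\Capa(K_n)$ and $K^N=\bigcup_{n\geq N}K_n$. The set $\IIC\cap K$ is finite if and only if $\IIC$ avoids $K^N$ for some $N$. By \eqref{IICq}, $K$ is IIC-transient if $\qS_o(K^N)\to0$, and IIC-recurrent if $\qS_o(K^N)=1$ for every $N$.

If $\sum_na_n<\infty$, the upper bound in \eqref{qest} gives $\qS_o(K^N)\preceq\sum_{n\geq N}a_n\to0$. So $K$ is IIC-transient.

For the converse we use the following lemma, which is proved in the next section.

\begin{lemma}\label{local}
Let $M\geq5$, let $R\geq1$ be an integer, let $x\in\VV$, and let $A\subset\Ball(x,R)$ be a set of vertices. Let $\varphi$ have law $\PP^U$, where $U=\{z:\rho(x,z)<5LR\}$. Start an independent diffusion $X$ from any point $y\in\Ball(x,MR)$. With probability at least $c(M)\Capa(A)R^{-\gamma}$, the diffusion visits a vertex connected to $A$ before time $\tau(x,LMR)$.
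\end{lemma}

Suppose that $\sum_na_n=\infty$. Put $\delta=1/(20L)$, $M=6/\delta$ and $R_n=\lfloor\delta2^n\rfloor$. We consider only those $n$ for which $R_n\geq1$ and $K_n\neq\emptyset$. The set $K_n$ is covered by a bounded number of balls of radius $R_n$ centered in $K_n$. By subadditivity there is $x_n\in K_n$ such that $A^{(n)}=K_n\cap\Ball(x_n,R_n)$ has capacity at least $c\,\Capa(K_n)$. Let
$$
U_n=\{z:\rho(x_n,z)<5LR_n\}\subset\{z:2^{n-1}<\br{o,z}<2^{n+2}\}.
$$
Fix an integer $p\geq3$ with $2^p\geq2+6L$. Restrict $n$ further to a residue class modulo $p$ along which $\sum a_n$ diverges. The domains $U_n$ are then disjoint.

Take the loop soup of (F1), and an independent diffusion $X$ from $o$. Let $\sigma_n=\tau(o,2^n)$. Let $E_n$ be the event that, during $[\sigma_n,\sigma_{n+p}]$, the diffusion visits a vertex that is joined to $A^{(n)}$ in the positivity set of the occupation field of the loops contained in $U_n$. Let $\mathcal H_n$ be generated by $X$ up to time $\sigma_n$ and by the loops contained in the domains $U_m$ with $m<n$. Then $E_n\in\mathcal H_{n+p}$, and the loops contained in $U_n$ are independent of $\mathcal H_n$ and $X$.

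We have $\rho(x_n,X_{\sigma_n})\leq3\cdot2^n\leq MR_n$, and $\Ball(x_n,LMR_n)\subset\Ball(o,2^{n+p}-1)$. By the strong Markov property and Lemma \ref{local},
$$
\PP(E_n\mid\mathcal H_n)\geq c\,a_n\qquad\text{almost surely.}
$$
L\'evy's extension of the Borel--Cantelli lemma shows that almost surely infinitely many $E_n$ occur. On $E_n$, the diffusion visits a cluster of the full occupation field that meets $K_n$. Hence $\qS_o(K^N)=1$ for every $N$, and $K$ is IIC-recurrent. This proves Theorem \ref{MT}. \qed

\section{Proof of Lemma \ref{local} and Corollary \ref{polar}.}
\begin{proof}[Proof of Lemma \ref{local}]
Here constants may depend on $M$. Choose a vertex $x'$ with $\rho(x,x')=4R$, and let $F=\VV\cap\Ball(x',R)$. For $w\in F$, let $\ell(w)$ be the local time of $X$ at $w$ up to time $\tau(x,LMR)$. Let $B=\{w\in F:\ell(w)>0\}$. By \eqref{restr} and the Markov property,
$$
\bE_y\ell(w)\geq G(y,w)/2\succeq R^{-\nu},\qquad
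\bE_y[\ell(w)\ell(w')]\leq\big(G(y,w)+G(y,w')\big)G(w,w').
$$
We also have $\sup_z\sum_{w\in F}G(z,w)\preceq R^\beta$. So the total mass $\ell(F)$ satisfies $\bE_y\ell(F)\succeq R^\beta$ and $\bE_y\ell(F)^2\preceq R^{2\beta}$. Since $\beta\neq\gamma$, the energy of $\ell$ satisfies
$$
\bE_y\sum_{w,w'\in F}\ell(w)\ell(w')k(w,w')\preceq R^\beta\max_{w\in F}\sum_{w'\in F}\br{w,w'}^{-\nu-\gamma}\preceq R^{\beta+\max\{\beta-\gamma,0\}} .
$$
By the Paley--Zygmund and Markov inequalities, with probability at least $c$ the mass is at least $cR^\beta$ and the energy is at most a constant times this bound. On that event, \eqref{defcap} and \eqref{expo} give
$$
\Capa(B)\succeq R^{\min\{\beta,\gamma\}}=R^{\nu-\gamma}.
$$

Condition on such a path. The set $B$ lies in $\Ball(x,5R)\setminus\Ball(x,2R)$. By \eqref{restr}, Proposition \ref{lower} applies with $x$ in place of $o$, and by subadditivity $S\succeq R^{-\nu}\Capa(B)\succeq R^{-\gamma}$. Thus
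$$
\PP^U(A\con B)\succeq\min\{1,\Capa(A)R^{-\gamma}\}\succeq\Capa(A)R^{-\gamma},
$$
where the last step uses \eqref{captriv}.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{qest}]
Apply Lemma \ref{local} with $M=5$, with center at a point of $A$, with radius $R=\br{x,A}+\diam A$, and with the diffusion started from $x$. Then use \eqref{mono}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{polar}]
Constants may now depend on $F$. Let $F^\eps$ be the closed $\eps$-neighbourhood of $F$, with $\eps$ small, and let $A=\Z^d\cap NF^\eps$. For large $N$,
$$
\mathrm{cap}_\gamma(F)\preceq N^{-\gamma}\Capa(A)\preceq\mathrm{cap}_\gamma(F^{2\eps}).
$$
For the first inequality, push a measure on $NF$ to the nearest lattice points. For the second, spread each atom of a measure on $A$ uniformly over a unit cube. Each operation increases the energy by at most a constant factor.

By \eqref{qest} and \eqref{IICq}, the probability that $N^{-1}\IIC$ meets $F^\eps$ is of order $N^{-\gamma}\Capa(A)$. In the Fell topology, meeting a given open set is an open condition, and meeting a given compact set is a closed condition. The portmanteau theorem therefore gives
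$$
\PP(\mathcal I\cap F\neq\emptyset)\preceq\mathrm{cap}_\gamma(F^{2\eps}),\qquad
\PP(\mathcal I\cap F^\eps\neq\emptyset)\succeq\mathrm{cap}_\gamma(F).
$$
Let $\eps\to0$. The set $\mathcal I$ is closed, and $\mathrm{cap}_\gamma$ is continuous along decreasing sequences of compact sets. We conclude that $\PP(\mathcal I\cap F\neq\emptyset)\asymp\mathrm{cap}_\gamma(F)$.
\end{proof}

\end{document}
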